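\documentclass{amsart}
\usepackage{amssymb,amscd}
\newtheorem{theorem}{Theorem}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\DM}{\mathcal D(M)}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\bG}{\mathbf G}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\aut}{aut}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Sp}{Sp}

\title[Arithmeticity and finite fundamental group]{Arithmeticity of pseudoisotopy class groups of manifolds with finite fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
It was announced in 1994 that the pseudoisotopy classes of diffeomorphisms of a closed orientable manifold of dimension $\ge5$ with finite fundamental group form a group commensurable to an arithmetic group. We give a short proof in odd dimensions. In every even dimension $\ge 6$ the statement is false, and we determine exactly which manifolds satisfy it.
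\end{abstract}

\maketitle

Throughout, $M$ is a closed, connected, oriented smooth manifold of dimension $n\ge5$ with finite fundamental group $\pi$. We write $\DM$ for its group of diffeomorphisms modulo pseudoisotopy, that is, modulo those $f$ for which $\mathrm{id}\sqcup f$ extends to a diffeomorphism of $M\times I$. Call a homomorphism an \emph{isogeny} if its kernel is finite and its image has finite index. Groups joined by a chain of isogenies are \emph{commensurable}.

For $\pi=1$, Sullivan [S] proved that $\DM$ is commensurable to an arithmetic group. His proof rests on the corresponding theorem for self-homotopy equivalences, which is also due to Wilkerson [W]. Krannich and Randal-Williams [KR] showed that finite kernels must be allowed here.

Triantafillou [T1, Theorem 1] announced the same conclusion for every finite $\pi$, with details in [T2]. Her method uses equivariant minimal models, surgery and the $G$-signature theorem. Bustamante, Krannich and Kupers [BKK] found a gap in the proof. They recovered, for $n\ge6$, its consequence that $\pi_0(\mathrm{Diff}\,M)$ is of \emph{finite type}, meaning that it has a classifying space with finite skeleta.

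The announced theorem cannot be proved as stated, because it is false: a counterexample is
\[
(\R P^3\times S^3)\,\#\,3(S^3\times S^3).
\]
We prove it for all the manifolds for which it is true.

The obstruction is defined as follows. Let $N$ be the universal cover of $M$, and let $D$ be the group of orientation-preserving $\pi$-equivariant diffeomorphisms of $N$ modulo equivariant pseudoisotopy. The map $D\to\DM$ is an isogeny. Indeed, its kernel consists of classes of deck transformations, and its image contains every orientation-preserving class which is trivial in $\mathrm{Out}(\pi)$. Let $q\colon D\to Q$ be the map onto the image of $D$ in $\mathrm{GL}(H_*(N;\Q))$.

An \emph{$m$-balanced} representation is a finite-dimensional real representation $V$ of $\pi$ with an invariant nondegenerate $(-1)^m$-symmetric form, of signature zero if $m$ is even. If $n=2k$ and $V$ is $(k+1)$-balanced, then $H^k(M;V)$ is a symplectic representation of $Q$. Meyer's signature cocycle on the symplectic group, recalled below, pulls back to a class $\mu_V\in H^2(Q;\R)$.

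\begin{theorem}
If $n$ is odd, $\DM$ is commensurable to an arithmetic group. If $n=2k$, this holds if and only if $\mu_V=0$ for every $(k+1)$-balanced $V$.
\end{theorem}

From this we can read off the even dimensions and the groups for which the announced theorem is correct.

\begin{theorem}
Let $n=2k$. Suppose that $\pi=1$, or that $k$ is even and each element of $\pi$ is conjugate to its inverse. Then $\DM$ is commensurable to an arithmetic group. In every other case $\mathcal D(M\#3(S^k\times S^k))$ is not commensurable to an arithmetic group.
\end{theorem}

The finiteness consequence is unaffected.

\begin{theorem}
The group $\DM$ is always of finite type.
\end{theorem}

As in [T1], this passes to $\pi_0(\mathrm{Diff}\,M)$ once the abelian kernel of its map to $\DM$ is known to be finitely generated. That is a matter of pseudoisotopy theory, which we do not discuss.

\section*{Proofs}

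There is a homotopy theoretical part and a geometric part, and together they settle the odd dimensions. The main simplification is in the first. Up to isogeny, the self-equivalences of $M$ are the centralizer of $\pi$ among those of $N$, and centralizers in arithmetic groups are arithmetic. Thus the simply connected theorem can be used as it stands, and no equivariant rational homotopy theory is needed. In the second part a bordism remark replaces the $G$-signature theorem. The even dimensions are treated last.

Algebraic groups are linear and defined over $\Q$. A homomorphism $\Gamma\to\bG(\Q)$ is called \emph{arithmetic} if its kernel is finite and its image is an arithmetic subgroup. We use the following standard facts; see [Se], [BS] and [K, \S2].

\begin{itemize}
\item[(A1)] Arithmetic subgroups remain arithmetic on intersecting with an algebraic subgroup and on applying a surjective morphism. They are virtually torsion-free and of finite type.
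\item[(A2)] Homomorphisms between the groups of rational points of unipotent groups are algebraic. If $\mathbf U\subset\bG$ is normal and unipotent, then $\bG(\Q)\to(\bG/\mathbf U)(\Q)$ is onto. A subgroup of $\bG(\Q)$ is arithmetic if its intersection with $\mathbf U$ and its image in $\bG/\mathbf U$ are.
\end{itemize}

Write $\Aut(X)$ for the monoid of self-homotopy equivalences of $X$, and put $\aut(X)=\pi_0\Aut(X)$. We need the theorem of Sullivan and Wilkerson in the following form [S, \S\S6, 10]; groups are identified with their opposites by inversion.

\begin{itemize}
\item[(SW)] Let $X$ be simply connected, with finitely generated homotopy groups vanishing above degree $n$, and let $\Lambda$ be its minimal model. In the algebraic group $\Aut\Lambda$, the kernel of the action on $H^{\le n}(\Lambda)$ is unipotent, and the automorphisms homotopic to the identity form a normal algebraic subgroup. The quotient $\bG_0$ by the latter satisfies $\bG_0(\Q)=\aut(X_\Q)$, and $\aut(X)\to\bG_0(\Q)$ is arithmetic.
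\end{itemize}

\subsection*{The homotopy theoretical part}
Let $B$ be the $n$th Postnikov section of $BSO$, and let $t\colon M\to B$ be given by the stable tangent bundle. Then
\[
[M,B]=[M,BSO],\qquad B_\Q\simeq\prod_{0<4i\le n}K(\Q,4i).
\]
Factor $t$ through a fibration $P\to B$, where $P$ is the $n$th Postnikov section of $M$. Let $X$ be the universal cover of $P$, so that $H_*(N;\Q)=H_{\le n}(X;\Q)$. Let $\cA$ be the monoid of fibre homotopy self-equivalences of $t\colon X\to B$. The deck transformations give a homomorphism $\pi\to\cA$.

We first add the bundle data to (SW), ignoring $\pi$.

\begin{theorem}
There is an arithmetic homomorphism $\pi_0\cA\to\bG(\Q)$ such that the action on $H_*(N;\Q)$ comes from an algebraic representation of $\bG$ with unipotent kernel. The groups $\pi_j\cA$, $j\ge1$, are finitely generated and vanish for $j>n$.
\end{theorem}

\begin{proof}
Consider the fibration sequence $\cA\to\Aut(X)\to\Map(X,B)$, and the analogous sequence for $X_\Q\to B_\Q$, with fibre $\cA_\Q$. The targets have no homotopy above degree $n$, so in each mapping space the source can be replaced by the finite complex $N$. By [HMR, II.3.11, II.5.4], the homotopy groups of these mapping spaces in positive degrees are finitely generated and are tensored with $\Q$ by rationalization, and $[X,B]\to[X,B_\Q]$ is finite-to-one. This gives the last assertion, and a map of exact sequences
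\[
\begin{CD}
0@>>>A@>>>\pi_0\cA@>>>\aut(X)_t@>>>1\\
@.@VVV@VVV@VVV\\
0@>>>A\otimes\Q@>>>\pi_0\cA_\Q@>>>\bG_p(\Q)@>>>1.
\end{CD}
\]
Here $A$ is the cokernel of $\pi_1\Aut(X)\to\pi_1\Map(X,B)$, the cocycle $p\in\bigoplus_{0<4i\le n}\Lambda^{4i}$ represents $X_\Q\to B_\Q$, and $\aut(X)_t$ and $\bG_p\subset\bG_0$ are the stabilizers of $[t]$ and $[p]$. The group $\aut(X)_t$ has finite index in the preimage of $\bG_p$. So both outer vertical maps are arithmetic, and by (A2) it is enough to make the bottom row algebraic.

Consider the algebraic group
\[
\widehat\bG=\Bigl\{(\alpha,b)\in\Aut\Lambda\times\bigoplus_{0<4i\le n}\Lambda^{4i-1}\ :\ \alpha p-p=db\Bigr\},
\]
with product $(\alpha,b)(\alpha',b')=(\alpha\alpha',b+\alpha b')$. Take $X_\Q$ to be the spatial realization of $\Lambda$. Maps to $B_\Q$ are given by closed forms, and homotopy classes of homotopies by primitives of their differences modulo exact forms. So realization defines a homomorphism $\widehat\bG(\Q)\to\pi_0\cA_\Q$. It is onto, since it covers $\bG_p(\Q)$ and the pairs $(1,b)$ give all of $A\otimes\Q$.

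The kernel $\mathbf U$ of $\widehat\bG\to\bG_p$ is unipotent. By (A2) the surjection $\mathbf U(\Q)\to A\otimes\Q$ is algebraic; let $\mathbf U'$ be its kernel. The normalizer of $\mathbf U'$ in $\widehat\bG$ contains $\widehat\bG(\Q)$. Let $\bG$ be its quotient by $\mathbf U'$. Then
\[
\bG(\Q)=\widehat\bG(\Q)/\mathbf U'(\Q)=\pi_0\cA_\Q .
\]
The quotient of $\bG$ by the vector group $A\otimes\Q$ is a subgroup of $\bG_p$ with the same rational points, so the bottom row is algebraic. The assertion about homology follows from (SW).
\end{proof}

Let $\cA^\pi\subset\cA$ consist of the equivariant maps, and put $E=\pi_0(\cA^\pi)$.

\begin{theorem}
The map from $E$ to the centralizer $C$ of the image of $\pi$ in $\pi_0\cA$ is an isogeny.
\end{theorem}

\begin{proof}
Since $\pi$ acts freely, $E\pi\times X\to X$ is an equivariant homotopy equivalence. Hence $\cA^\pi$ is equivalent to the space of homotopy fixed points of the conjugation action on $\cA$. That space is the loop space of $\Map(B\pi,B\cA)$ at the given action. In the fibration sequence
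\[
F\longrightarrow\Map(B\pi,B\cA)\longrightarrow\Map(B\pi,B\pi_0\cA)
\]
the base has fundamental group $C$. We get an exact sequence
\[
\pi_1F\to E\to C\to\pi_0F .
\]
Now $F$ is the space of sections of a fibration over $B\pi$ whose fibre is the universal cover of $B\cA$. The groups $H^j(\pi;\pi_j\cA)$ and $H^{j+1}(\pi;\pi_j\cA)$ are finite for $j\ge1$ and zero for $j>n$. By obstruction theory $\pi_1F$ and $\pi_0F$ are finite.
\end{proof}

The map $M\to P$ is $(n+1)$-connected. Therefore $E$ is also the group of homotopy classes of pairs consisting of an equivariant self-equivalence $f$ of $N$ and a homotopy $t\bar f\simeq t$, where $\bar f$ is the induced map of $M$. Let $E^s\subset E$ be the subgroup where $\bar f$ is simple and of degree one.

\begin{theorem}
There is an algebraic subgroup $\bG^s\subset\bG$ such that $E^s\to\bG^s(\Q)$ is arithmetic.
\end{theorem}

\begin{proof}
Let $\mathbf C\subset\bG$ be the centralizer of the image of $\pi$. That image has a finite preimage in $\pi_0\cA$, which the preimage of $\mathbf C$ permutes by conjugation. So $C$ has finite index in the preimage of $\mathbf C$, and $E\to\mathbf C(\Q)$ is arithmetic by Theorems 4 and 5.

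Each irreducible representation $r$ of $\pi$ over $\overline\Q$ gives a character of $\mathbf C$,
\[
\chi_r(g)=\prod_j\det\bigl(g\mid r\otimes_\pi H_j(N;\Q)\bigr)^{(-1)^j2|\pi|}.
\]
The Galois group permutes these characters, so their common kernel $\bG^s$ is defined over $\Q$. The homomorphisms $\det_r^{2|\pi|}$ are well defined on $\mathrm{Wh}(\pi)$, and their common kernel is finite because $K_1(\Z\pi)\to K_1(\overline\Q\pi)$ has finite kernel [O, Chapter 2].

Whitehead torsion is a homomorphism $\mathrm{wh}\colon E\to\mathrm{Wh}(\pi)$, since the maps are equivariant. Over a field, the torsion of a self-equivalence of a based complex is the alternating product of its determinants on homology. Thus $\det_r^{2|\pi|}\circ\,\mathrm{wh}=\chi_r$, and $E^s$ has finite index in the preimage of $\bG^s$.
\end{proof}

\subsection*{The geometric part}
Let $V$ be $m$-balanced, and let $W$ be a compact oriented $2m$-manifold with a principal $\pi$-cover. Write $\sigma_V(W)$ for the signature of the symmetric form on $H^m(W,\partial W;V)$. It is additive under gluing along boundary components. \emph{It vanishes when $W$ is closed.} Indeed, it is then a bordism invariant, $\Omega_*(B\pi)\otimes\Q=\Omega_*\otimes\Q$, and for a trivial cover the form is $H^m(W;\R)\otimes V$, which has signature zero.

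We use the surgery exact sequence for the simple smooth structure sets $\cS(M)$ and $\cS_\partial(M\times I)$ [Wa1, Chapter 10]. The groups $L_j=L^s_j(\Z\pi)$ are finitely generated. They are finite for odd $j$, and for even $j$ the multisignature has finite kernel [Wa1, \S13A], [Wa2].

Tensoring with $V$ defines $\sigma_V\colon L_{2m}\to\Z$. On the surgery obstruction of a normal map $W\to W'$ it takes the value $\sigma_V(W)-\sigma_V(W')$. Let $L^0_{2m}$ be the common kernel of the $\sigma_V$, and put $L_j^0=L_j$ for odd $j$. The $\sigma_V$ determine the multisignature up to multiples of the regular representation. To see this for odd $m$, take unitary representations with the imaginary part of the inner product. For even $m$, take orthogonal representations plus negative definite trivial ones of the same dimension.

It follows that $L_j^0$ contains $L_j(\Z)$ with finite index. The latter acts on structure sets by adding homotopy spheres, which form a finite group [KM]. Hence \emph{$L^0_{n+1}$ and $L^0_{n+2}$ act with finite orbits} on $\cS(M)$ and $\cS_\partial(M\times I)$ respectively. We also have:

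\begin{itemize}
\item[$(*)$] Suppose a normal map $W\to M\times I$ restricts on the two ends to simple degree one self-equivalences of $M$ with equivariant lifts to $N$. Then its surgery obstruction lies in $L^0_{n+1}$.
\end{itemize}
Indeed, the lifts identify the induced covers of both ends with $N$. Gluing the ends gives a closed manifold with a $\pi$-cover. So $\sigma_V(W)=0$, and likewise $\sigma_V(M\times I)=0$.

The stable derivative defines a homomorphism $d\colon D\to E^s$. Let $K$ be its kernel.

\begin{theorem}
The image of $d$ has finite index. Wall realization gives a homomorphism $L_{n+2}\to K$, $x\mapsto f_x$, whose image has finite index.
\end{theorem}

\begin{proof}
Let $\Aut^\pi(N)$ be the monoid of equivariant self-equivalences of $N$, and let $\bar E$ be the image of $E^s$ in $\pi_0\Aut^\pi(N)$. The group $\bar E$ acts on $\cS(M)$, and the stabilizer of the identity is the image of $D$. Elements of $\bar E$ preserve the stable tangent bundle, so their normal invariants lie in the finite kernel of $[M,G/O]\to[M,BSO]$. By $(*)$, two of them with the same normal invariant lie in one orbit of $L^0_{n+1}$. So the $\bar E$-orbit of the identity is finite, and the image of $D$ in $\bar E$ has finite index.

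It remains to compare $J=\ker(D\to\bar E)$ with $J'=\ker(E^s\to\bar E)$. By the $s$-cobordism theorem, each element of $\cS_\partial(M\times I)$ is represented by a homotopy from the identity to a diffeomorphism. Lift it to $N$ and take the endpoint. This gives the top row of a commutative diagram of groups with exact rows
\[
\begin{CD}
\pi_1\Aut^\pi(N)@>>>\cS_\partial(M\times I)@>>>J@>>>1\\
@|@VV\theta V@VVdV\\
\pi_1\Aut^\pi(N)@>>>[\Sigma M_+,B]@>>>J'@>>>1.
\end{CD}
\]
Here $[\Sigma M_+,B]=\pi_1(\Map(M,B),t)$. The map $\theta$ records the stable automorphism of $TM$ obtained by carrying the derivative back along the homotopy. Up to sign, this is the clutching function of the vector bundle underlying the normal invariant. So $\pm\theta$ is the normal invariant followed by $G/O\to B$.

Put $\mathcal N=[\Sigma M_+,G/O]$ and consider the exact sequence of groups
\[
L_{n+2}\longrightarrow\cS_\partial(M\times I)\longrightarrow\mathcal N\overset{s}{\longrightarrow}L_{n+1}.
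\]
Since $G/O\to BSO$ is a rational equivalence, $\mathcal N\to[\Sigma M_+,B]$ is rationally onto, and its rational kernel is the contribution $\pi_{n+1}(G/O)\otimes\Q$ of the top cell. By $(*)$, $s\otimes\Q$ takes values in $L_{n+1}(\Z)\otimes\Q$. By [KM] it maps $\pi_{n+1}(G/O)\otimes\Q$ isomorphically onto this space. Thus $\ker s\to[\Sigma M_+,B]$ is a rational isomorphism of finitely generated abelian groups.

So $\theta$ has finite cokernel, and the image of $L_{n+2}$ has finite index in $\ker\theta$. By the diagram, $d(J)$ has finite index in $J'$, and $K$ is the image of $\ker\theta$.
\end{proof}

\begin{proof}[Proof of Theorem 1 for odd $n$, and of Theorem 3]
If $n$ is odd then $L_{n+2}$ is finite. So $d$ is an isogeny, and Theorem 6 applies. For every $n$ the group $K$ is finitely generated and virtually abelian, and $D/K$ is commensurable to an arithmetic group. Finite type is preserved by extensions and by commensurability, which gives Theorem 3.
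\end{proof}

Theorems 4, 6 and 7 also show, with (A1), that for every $n$:
\begin{itemize}
\item[$(**)$] $\ker q$ is virtually solvable, and $Q$ is an arithmetic subgroup of an algebraic subgroup of $\mathrm{GL}(H_*(N;\Q))$.
\end{itemize}

\subsection*{Even dimensions}
Let $n=2k$. Now $K$ can be infinite; no such term appears in [T1, Theorem 6]. We have to decide whether it splits off up to isogeny.

Let $Y$ be a pair of pants and $H$ a real symplectic vector space. For $a,b\in\Sp(H)$, let $\tau(a,b)$ be the signature of $H^1(Y,\partial Y;H)$, where the local system has monodromies $a$ and $b$. This is Meyer's cocycle [Me]. It is a normalized bounded $2$-cocycle, it is additive in $H$, and it changes sign with the symplectic form. Its class in $H^2(\Sp_6(\Z);\R)$ is nonzero, since some closed surface bundle with fibre of genus $3$ has nonzero signature [Me]. For a $(k+1)$-balanced $V$ and $H=H^k(M;V)$, its pullback $\tau_V$ to $Q$ represents $\mu_V$.

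For $f\in D$, the mapping torus $T_f$ of $\bar f$ is $\pi$-covered by the mapping torus of $f$. Up to diffeomorphism this cover depends only on the class of $f$. As $\Omega_{n+1}(B\pi)$ is finite, some $\ell>0$ copies of $T_f$ bound a manifold $W$ over $B\pi$. Put
\[
\rho_V(f)=\sigma_V(W)/\ell .
\]
This is well defined because $\sigma_V$ is additive and vanishes on closed manifolds. After fixing the sign convention for $\tau_V$, we claim that
\begin{align}
\rho_V(f)+\rho_V(g)-\rho_V(fg)&=\tau_V(qf,qg)&&(f,g\in D),\\
\rho_V(f_x)&=\pm\sigma_V(x)&&(x\in L_{n+2}).
\end{align}

The left side of (1) is $\sigma_V(W)$, where $W$ is the $M$-bundle over $Y$ with monodromies $f$ and $g$. The Leray spectral sequence of $(W,\partial W)$ has only the columns $1$ and $2$. So $H^{k+1}(W,\partial W;V)$ maps onto $H^1(Y,\partial Y;H^k(M;V))$. The kernel pairs trivially with everything, since such products have filtration $3$. By multiplicativity the induced form is Meyer's, up to a universal sign. This proves (1).

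For (2), take the normal cobordism over $M\times I\times I$ which realizes $x$, and glue its two faces over $M\times\partial I\times I$. The result is a cobordism from $M\times S^1$ to $\pm T_{f_x}$ with twisted signature $\sigma_V(x)$. Since $\sigma_V(M\times D^2)=0$, this proves (2).

\begin{proof}[Proof of Theorem 1 for even $n$]
Suppose all $\mu_V$ vanish. Then $\tau_V$ is the coboundary of a function $c_V\colon Q\to\R$ with $c_V(1)=0$. By (1), $\rho_V-c_V\circ q$ is a homomorphism $D\to\R$, and it equals $\rho_V$ on $K$. Choose finitely many $V$ such that the $\sigma_V$ have common kernel $L^0_{n+2}$, and combine these homomorphisms into one map $h$. By (2) and Theorem 7, $h|_K$ has finite kernel, because $L^0_{n+2}$ has finite image in $K$.

The group $h(D)$ is finitely generated and free abelian. Project it onto the direct summand $\Z^r$ which contains $h(K)$ with finite index. Together with $d$ this gives an isogeny $D\to E^s\times\Z^r$, and Theorem 6 applies.

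Conversely, suppose $D$ is commensurable to an arithmetic group. Then some subgroup $\Gamma\subset D$ of finite index has an arithmetic homomorphism $\Gamma\to\mathbf H(\Q)$. Indeed, this property clearly passes from the target of an isogeny to the source. It also passes from the source to the target, since the arithmetic image may be taken torsion-free. Shrinking $\Gamma$ and $\mathbf H$, we may assume that $\mathbf H$ is connected and that the image of $\Gamma$ is Zariski dense.

Write $\mathbf H=\mathbf R\mathbf S$, where $\mathbf R$ is the solvable radical, $\mathbf S$ is semisimple and $\mathbf R\cap\mathbf S$ is finite. Let $\Gamma_R,\Gamma_S\subset\Gamma$ be the preimages of $\mathbf R$ and $\mathbf S$, and put
\[
\Delta=\Gamma_R\cdot(\Gamma\cap\ker q).
\]
By $(**)$, $\Delta$ is a virtually solvable normal subgroup of $\Gamma$. Its image in the semisimple group $\mathbf H/\mathbf R$ has normal, virtually solvable Zariski closure, and is therefore finite. Both $\Gamma$ and $\Gamma_S$ have arithmetic images in $\mathbf H/\mathbf R$. Hence $\Gamma_S\to\Gamma/\Delta$ is an isogeny. Isogenies induce injections on real cohomology, so
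\[
H^2(\Gamma/\Delta;\R)\longrightarrow H^2(\Gamma;\R)
\]
is injective.

A surjection with amenable kernel induces an isomorphism on bounded real cohomology [G, \S3.1]. This applies to $q(\Gamma)\to\Gamma/\Delta$. Since $\tau_V$ is bounded, $\mu_V|_{q(\Gamma)}$ is pulled back from a class in $H^2(\Gamma/\Delta;\R)$. By (1) that class vanishes on $\Gamma$, so it is zero. As $q(\Gamma)$ has finite index in $Q$, we get $\mu_V=0$.
\end{proof}

\begin{proof}[Proof of Theorem 2]
In the two cases listed, every $(k+1)$-balanced $V$ has an equivariant automorphism which reverses the sign of its form. This is clear for $\pi=1$. In the other case the form is the imaginary part of an invariant unitary structure. The character of this unitary representation is real, so $V$ has an equivariant antiunitary automorphism. In both cases $\tau_V=-\tau_V$, and Theorem 1 applies.

In the remaining cases we change notation and let $M=M_0\#3(S^k\times S^k)$. Put $\epsilon=(-1)^k$, and let $c\mapsto\bar c$ be the involution of $\Q\pi$ which inverts group elements. The module $H_k(N)$ has an orthogonal summand which is free over $\Z\pi$ on the standard classes $a_i,b_i$, $1\le i\le3$. We claim that for $i\ne j$ and $c\in\Z\pi$ the group $Q$ contains the maps
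\begin{align*}
u_{ij}(c)&\colon\ b_i\mapsto b_i+ca_j,\quad b_j\mapsto b_j-\epsilon\bar c\,a_i,\\
v_{ij}(c)&\colon\ a_i\mapsto a_i+cb_j,\quad a_j\mapsto a_j-\epsilon\bar c\,b_i,
\end{align*}
which fix the other basis elements and the remaining summands of $H_*(N;\Q)$.

These maps are additive in $c$, so we may assume $c\in\pi$. Join the $i$th and $j$th summands along an arc, chosen so that the resulting punctured copy of $\#2(S^k\times S^k)$ has a lift carrying $a_i,b_i,ca_j,cb_j$. For $k\ge3$, every automorphism of the middle homology of this submanifold which preserves the intersection form and the normal bundles of embedded spheres is induced by a diffeomorphism fixed near the boundary [Wa3], [Kr, Theorem 2]. Both maps above define such automorphisms, as each basis element goes to itself or to a sum of two disjoint framed spheres. Extending by the identity proves the claim.

Next choose a nonzero central element $z\in\Z\pi$ with $\bar z=-\epsilon z$. For odd $k$ take the sum of all elements of $\pi$. For even $k$ take $w-\bar w$, where $w$ is the sum of a conjugacy class different from its inverse. Let $e$ be the central idempotent with $z\Q\pi=e\Q\pi$, and let $z'\in e\Q\pi$ satisfy $zz'=e$. The elements $za_i,eb_i$ form a basis of a summand $e\Q\pi\otimes\Q^6$ of $H_k(N;\Q)$. Let $\Sp_6$ act on the factor $\Q^6$, and trivially on the orthogonal complement and in all other degrees.

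Choose $\ell>0$ with $\ell z'\in\Z\pi$. Then
\begin{align*}
u_{ij}(z)&\colon\ eb_i\mapsto eb_i+za_j,\quad eb_j\mapsto eb_j+za_i,\\
v_{ij}(\ell z')&\colon\ za_i\mapsto za_i+\ell eb_j,\quad za_j\mapsto za_j+\ell eb_i.
\end{align*}
These are nontrivial elements of the root groups of $\Sp_6$ for the roots $\pm(x_i+x_j)$, $i\ne j$. Those root groups generate $\Sp_6$, because $x_i-x_l=(x_i+x_j)-(x_j+x_l)$ and $2x_i=(x_i+x_j)+(x_i-x_j)$. So the Zariski closure of $Q$ contains $\Sp_6$. By $(**)$ and (A1), $Q$ contains a subgroup $Q'$ of finite index in $\Sp_6(\Z)$.

Let $V$ be $(k+1)$-balanced, with form $\langle\ ,\ \rangle$. By Poincar\'e duality $H^k(M;V)\cong V\otimes_\pi H_k(N)$. As a symplectic representation of $Q'$, this is the orthogonal sum of a trivial representation and $eV\otimes\R^6$. Pairing $v\otimes za_i$ with $v'\otimes eb_i$ shows that the form on the latter is, up to a nonzero constant, the product of the standard symplectic form with the symmetric form
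\[
\beta(v,v')=\langle v,zv'\rangle\qquad(v,v'\in eV).
\]
On diagonalizing $\beta$ we see that $\mu_V|_{Q'}$ is $\pm\operatorname{sign}(\beta)$ times the restriction of Meyer's class from $\Sp_6(\Z)$. That restriction is nonzero, by transfer.

It remains to choose $V$ with $\operatorname{sign}(\beta)\ne0$. For odd $k$, take the positive definite regular representation plus a negative definite trivial one of dimension $|\pi|$. Then $eV=V^\pi$ and $\operatorname{sign}(\beta)=1-|\pi|\ne0$. For even $k$, take an irreducible unitary representation on which $z$ is nonzero, with the imaginary part of its inner product. Then $z$ acts as a nonzero imaginary scalar, so $\beta$ is definite. In both cases $\mu_V\ne0$, and Theorem 1 completes the proof.
\end{proof}

\section*{Acknowledgments}

Several ideas above are borrowed. Comparing diffeomorphisms with homotopy equivalences that carry Pontryagin data is Sullivan's method [S, \S13]. Its use for finite $\pi$, with equivariant signatures to control the surgery obstructions, is Triantafillou's [T1], [T2]; our truncation of $BSO$ does the job of her deleted point. The proof of Theorem 4 follows the pattern that Kupers [K] uses for relative homotopy equivalences. The determinant argument in Theorem 6 is that of [BKK, Theorem 2.2], and [BKK, \S2.2] contains the closest earlier version of the surgery argument. For surfaces, formulas like (1) appear in [A] and [CHH]. The use of Meyer's class against arithmeticity is suggested by [KR], where it produces a finite central extension. The structure of the present counterexamples differs in that the kernel is infinite. We have not found the criterion of Theorem 1 or the examples of Theorem 2 in the literature.

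\end{document}
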